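# Saturation on flag manifolds: optimal band forms, and Schubert vanishing in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a saturation theorem and a min–max formula for intersections of Schubert and Hessenberg conditions on the complex flag manifold. It follows that a band pattern can be achieved for every complex $n\times n$ matrix by unitary similarity if and only if it has at most $\binom n2$ zeros. It also follows that the vanishing of Schubert structure constants in type A is decidable in deterministic polynomial time, as is the universality of any staircase zero pattern.

## 1. Introduction

A zero pattern is *universal* if every complex $n\times n$ matrix is unitarily similar to a matrix with those zeros. An and Đoković [AD1, AD2] asked which patterns are universal. They showed that it suffices for a certain product in the cohomology of the flag manifold $\mathrm{Fl}(n)$ to be nonzero. Their question is thus close to the classical problem of deciding when a product of Schubert classes is nonzero. We treat both by one method.

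### Band forms

A matrix $(a_{ij})$ is *$(p,q)$-banded* if $a_{ij}=0$ whenever $i-j>p$ or $j-i>q$. Schur's theorem says that the $(0,n-1)$ band is universal. The tridiagonal band is universal exactly for $n\le4$, by work of Longstaff and Sturmfels [Lo], Fong and Wu [FW], and Pati [Pa]. The criterion of [AD1] can be evaluated for an individual pattern, but it is a signed sum of $n!$ coefficients. To my knowledge the optimal bandwidth for general $n$ was unknown, even asymptotically.

**Theorem A.** *Let $0\le p,q\le n-1$. Every complex $n\times n$ matrix is unitarily similar to a $(p,q)$-banded matrix if and only if*
$$\binom{n-p}2+\binom{n-q}2\le\binom n2. \tag{1}$$

So the least universal symmetric bandwidth is
$$n-\left\lfloor\tfrac12\big(1+\sqrt{2n^2-2n+1}\big)\right\rfloor\sim\big(1-\tfrac1{\sqrt2}\big)n.$$
Pati's theorem is the case $(n,p,q)=(4,1,1)$ of Theorem A.

### Schubert calculus

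For $u\in S_n$ let $\sigma_u\in H^{2\ell(u)}(\mathrm{Fl}(n))$ be the Schubert class, and write $\sigma_u\sigma_v=\sum_w c_{u,v}^w\sigma_w$.

For Grassmannians, nonvanishing is well understood. It satisfies saturation [KT], is characterized by Horn's inequalities [Kly, KT, Be], and is decidable in polynomial time [DM, MNS]. For general flag manifolds, the best previous results were the following.

- Kirillov's conjectural extension of saturation, which scales Lehmer codes, is false in both directions [PR2, PS].
- There are necessary inequalities [BK], and an exact criterion in terms of the generic rank of a matrix [Pu].
- Pak and Robichaux [PR1] used this criterion to give a *randomized* polynomial-time algorithm. They left open whether the problem is in $\mathsf P$, even for two-step flag manifolds [PR2, §4].

For $u\in S_n$, define its *inflation* $u\otimes1_N\in S_{nN}$ by
$$(i-1)N+a\longmapsto (u(i)-1)N+a\qquad(1\le i\le n,\ 1\le a\le N).$$

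**Theorem B (saturation).** *For all $u_1,\dots,u_r\in S_n$ and $N\ge1$,*
$$\sigma_{u_1}\cdots\sigma_{u_r}\ne0\ \text{ in } H^*(\mathrm{Fl}(n))\iff \sigma_{u_1\otimes1_N}\cdots\sigma_{u_r\otimes1_N}\ne0\ \text{ in } H^*(\mathrm{Fl}(nN)).$$
*In particular, $c_{u,v}^w\neq0$ if and only if $c_{u\otimes1_N,\,v\otimes1_N}^{\,w\otimes1_N}\ne0$.*

For Grassmannian permutations, inflation replaces each box of a Young diagram by an $N\times N$ square. If $c^{N\nu}_{N\lambda,N\mu}\ne0$, then conjugation symmetry and the semigroup property make the inflated coefficient nonzero. Hence Theorem B extends the Knutson–Tao theorem.

Let $F_j=\langle e_1,\dots,e_j\rangle\subseteq\mathbb C^n$. A *chain* $L$ is a sequence of subspaces $L_1\subseteq\dots\subseteq L_n$ with $L_j\subseteq F_{j-1}$. Put $U_j(u)=\langle e_i: i<j,\ u(i)>u(j)\rangle$.

**Theorem C (inequalities).** *We have $\sigma_{u_1}\cdots\sigma_{u_r}\ne0$ if and only if there are invertible upper triangular matrices $b_1,\dots,b_r$ such that every chain satisfies*
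$$\sum_{s=1}^r\sum_{j=1}^n\dim\big(L_j\cap b_sU_j(u_s)\big)\le\sum_{j=1}^n\dim L_j.$$
*In that case general $b_1,\dots,b_r$ have this property.*

A *Hessenberg function* is a nondecreasing map $h:[n]\to[n]$ with $h(j)\ge j$. Two such functions $h,h'$ define a *staircase pattern*: $a_{ij}=0$ whenever $i>h(j)$ or $j>h'(i)$.

**Theorem D (algorithm).** *The following can be decided in deterministic polynomial time:*

1. *given $u_1,\dots,u_r\in S_n$ in one-line notation, whether $\sigma_{u_1}\cdots\sigma_{u_r}=0$, and in particular whether $c_{u,v}^w=0$;*
2. *whether a given staircase pattern is universal.*

By pullback, Theorems B–D cover all partial flag manifolds of type A. I do not treat other Lie types or non-staircase patterns, and I give no counting rule for $c^w_{u,v}$.

### Method

If a general instance of an intersection problem has no solution, then the solvable instances have too many solutions. This excess is visible in the space of *pairs* of solutions. We parametrize that space by formulas that still make sense when scalars are replaced by matrices, so the excess survives inflation. Consequently, the generic rank in the tangent criterion equals a noncommutative rank.

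The use of tangent spaces follows Belkale [Be] and Purbhoo [Pu]. Analogous results for quivers are due to Schofield [Sc] and Crawley-Boevey [CB]. The parametrization adapts those of Deodhar [De] and Curtis [Cu]. Beyond standard algebraic geometry, we use two results on noncommutative rank, stated in §§4 and 5.

## 2. Intersection problems

We work over $\mathbb C$. Let $M_{d\times e}$ be the space of $d\times e$ matrices, let $M_n=M_{n\times n}$, and let $E_{ij}$ be the matrix units. Let $\mathfrak b$ and $\mathfrak n$ be the upper triangular and strictly upper triangular matrices in $M_n$. Put $D=\binom n2$, and let $w_0\in S_n$ be the longest permutation.

Identify $M_{nN}$ with $M_n\otimes M_N$. Let $G_N=GL_{nN}$, let $B_N$ be the group of invertible elements of $\mathfrak b\otimes M_N$, and let $\mathcal F_N=G_N/B_N$. A permutation $w\in S_n$ is identified with the matrix $w\otimes1_N$, where $we_i=e_{w(i)}$. We omit the subscript when $N=1$.

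We consider two kinds of *conditions*. Each specifies an action of $G_N$ on $M_{nN}$, a $B_N$-stable subvariety $V_N\subseteq M_{nN}$, a subspace $R\subseteq\mathfrak n$, and a set of *parameters of size $N$*.

**The Schubert condition of $u\in S_n$.** Put $w=u^{-1}w_0$. The action is left multiplication, and
$$V_N=B_NwB_N,\qquad R=\mathfrak n\cap w\mathfrak nw^{-1}=\langle E_{ij}:i<j,\ u(i)>u(j)\rangle.$$
A parameter is an element $b\in B_N$.

**The Hessenberg condition of $h$.** Put $H=\{A\in M_n:AF_j\subseteq F_{h(j)}\text{ for all }j\}$. The action is conjugation, and
$$V_N=H\otimes M_N,\qquad R=\langle E_{ij}:j>h(i)\rangle.$$
A parameter is an element $A\in H\otimes M_N$. Here $R$ is the annihilator of $H$ under the trace form. Both spaces are stable under left and right multiplication by $\mathfrak b$, and therefore $HR$ and $RH$ lie in $\mathfrak n$.

A *problem* is a list of conditions, indexed by $s=1,\dots,r$. Its incidence variety is
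$$X_N=\{(gB_N,y)\in\mathcal F_N\times M_{nN}^r:\ g^{-1}\cdot y_s\in V_{s,N}\text{ for all }s\}.$$
It is a bundle over $\mathcal F_N$ with fibre $\prod_sV_{s,N}$, so it is smooth and irreducible. Let $\pi_N:X_N\to M_{nN}^r$ be the projection, and let $\delta_N$ be the codimension of the closure of its image. We call $\delta=\delta_1$ the *defect*.

**Lemma 1.**

(a) *For the Schubert conditions of $u_1,\dots,u_r$, we have $\delta_N=0$ if and only if $\prod_s\sigma_{u_s\otimes1_N}\neq0$.*

(b) *For the Hessenberg conditions of $h,h'$, we have $\delta=0$ if and only if their staircase pattern is universal.*

*Proof.* (a) The fibre of $\pi_N$ over $y\in G_N^r$ is the intersection of the translated cells $y_sB_Nw_0u_sB_N/B_N$. Consider the preimage of $B_Nw_0uB_N/B_N$ in $\mathrm{Fl}(nN)$. It is open and dense in the Schubert variety indexed by the longest element of the coset $(w_0u\otimes1_N)S_N^n$. That element is $\tilde w_0(u\otimes1_N)$, where $\tilde w_0$ is longest in $S_{nN}$. So this Schubert variety has class $\sigma_{u\otimes1_N}$. By Kleiman's transversality theorem [Kle], general translates of these open subsets meet exactly when the product of the classes is nonzero.

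(b) A matrix $A$ has the pattern if and only if $(A,A^*)\in H\times H'$. Since $G=U(n)B$, the image of $\pi$ is $U(n)\cdot(H\times H')$. So the pattern is universal if and only if this image contains every pair $(A,A^*)$. These pairs form a real form of $M_n^2$ and hence are Zariski dense. The image is Zariski closed because $\mathcal F$ is projective. ∎

Let $x$ and $x'$ be tuples of parameters, one for each condition, of sizes $d$ and $e$. Write their components as $b_s,A_s$ and $b'_s,A'_s$. Define
$$\Phi_{x,x'}:\bigoplus_sR_s\otimes M_{d\times e}\longrightarrow\mathfrak n\otimes M_{d\times e},$$
$$(Y_s)\longmapsto\sum_{s\text{ Schubert}}b_sY_s(b'_s)^{-1}+\sum_{s\text{ Hessenberg}}(A_sY_s-Y_sA'_s).$$
We will repeatedly use that, in an irreducible family of linear maps, the nullity takes its minimum on a dense open set.

**Lemma 2.** *We have $\dim X_N=N^2\dim X$. Moreover $\delta_N=\min_x\dim\ker\Phi_{x,x}$, where $x$ runs over parameters of size $N$. In particular $\delta\ge\sum_s\dim R_s-D$.*

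*Proof.* For a Schubert condition, write a point of $V_N$ as $y=bw\tilde b$, and translate tangent vectors at $y$ on the right by $y^{-1}$. The tangent space of $V_N$ becomes $b\big((\mathfrak b+w\mathfrak bw^{-1})\otimes M_N\big)b^{-1}$. Its annihilator under the trace form is $b(R\otimes M_N)b^{-1}$. An element $\xi\in\mathfrak{gl}_{nN}$ moves $y$ in the direction $\xi$.

For a Hessenberg condition, the annihilator of the tangent space at $A$ is $R\otimes M_N$. The element $\xi$ moves $A$ in the direction $[\xi,A]$, and $\operatorname{tr}(Y[\xi,A])=\operatorname{tr}((AY-YA)\xi)$.

In both cases $V_N$ has codimension $N^2\dim R$. Since $\dim\mathcal F_N=N^2D$, the first claim follows.

Every point of $X_N$ is a $G_N$-translate of a point $(B_N,y)$. There, the image of $d\pi_N$ is the sum of $T_y\prod_sV_{s,N}$ and the tangent space to the orbit of $y$. By the above, its annihilator is isomorphic to $\ker\Phi_{x,x}$, where $x$ consists of the $b_s$ and $A_s$. In characteristic zero, the maximal rank of $d\pi_N$ is the dimension of the image of $\pi_N$. ∎

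For Schubert conditions and $N=1$, this is Purbhoo's criterion [Pu].

## 3. The saturation theorem

A *formula* is an $n\times n$ array of noncommutative polynomials in finitely many variables and in the inverses of certain designated variables. Let $T_N$ be the irreducible variety of substitutions of $N\times N$ matrices for the variables, with the designated ones invertible. A formula defines a morphism $T_N\to M_{nN}$ for every $N$.

**Lemma 3.** *Fix a condition and $v\in S_n$. There are finitely many formulas whose values lie in $V_N\cap v\cdot V_N$ for every $N$, and whose values for $N=1$ cover $V\cap v\cdot V$.*

*Proof.* For a Hessenberg condition, $H\cap vHv^{-1}$ is a coordinate subspace, so one linear formula suffices.

For Schubert conditions we prove the following by induction on $\ell(w)$. There is a finite list of pairs $(c,z)$, with $c$ a formula and $z\in S_n$, such that
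$$c(T_N)\subseteq B_NwB_N\cap vB_Nz\quad\text{for all }N,\qquad BwB=\bigcup_c c(T_1)B. \tag{2}$$
For $w=1$ take the pair $(1,v^{-1})$.

Suppose (2) holds for $w$, and let $\rho=(i,i+1)$ with $w(i)<w(i+1)$. For a new variable $t$, put
$$a^+(t)=1+E_{i,i+1}\otimes t,\qquad a^-(t)=1+E_{i+1,i}\otimes t.$$
Every element of $B_N$ has the form $a^+(t)b$ with $\rho b\rho\in B_N$. Also $wa^+(t)w^{-1}\in B_N$. Hence
$$B_NwB_N\rho B_N=B_Nw\rho B_N.$$
For invertible $t\in M_N$, the identity
$$\begin{pmatrix}1&0\\t&1\end{pmatrix}=\begin{pmatrix}1&t^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}t&1\\0&-t^{-1}\end{pmatrix}$$
shows that $a^-(t)\in B_N\rho B_N$. For $N=1$ it also gives the second equality in
$$B\rho B=\bigcup_{t\in\mathbb C}a^+(t)\rho B=\rho B\cup\bigcup_{t\ne0}a^-(t)B. \tag{3}$$

Replace each pair $(c,z)$ as follows.

- If $z(i)<z(i+1)$, then $za^+(t)z^{-1}\in B_N$. Use the pair $(c\,a^+(t)\rho,\ z\rho)$.
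- If $z(i)>z(i+1)$, then $za^-(t)z^{-1}\in B_N$. Use the two pairs $(c\rho,\ z\rho)$ and $(c\,a^-(t),\ z)$, with $t$ designated invertible.

The new list satisfies the inclusions in (2) for $w\rho$. It has the covering property by (3). This completes the induction.

The sets $vBzB$, for $z\in S_n$, are disjoint. So $BwB\cap vBwB$ is the union of the sets $c(T_1)B$ over the pairs with $z=w$. Multiply each of these formulas on the right by an upper triangular array of new variables, with the diagonal ones designated invertible. The resulting formulas prove the lemma. ∎

**Theorem 4.** *For every problem and every $N$, we have $\delta_N=N^2\delta$.*

*Proof.* Let $x_0$ have size $1$, with $\dim\ker\Phi_{x_0,x_0}=\delta$. For $x=x_0\otimes1_N$, the map $\Phi_{x,x}$ is a direct sum of $N^2$ copies of $\Phi_{x_0,x_0}$. Hence $\delta_N\le N^2\delta$.

The fibre of $\pi_N$ through a general point of $X_N$ has dimension
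$$f_N=\dim X_N-rn^2N^2+\delta_N.$$
By Lemma 2, it remains to prove $f_N\ge N^2f_1$. Consider the space of pairs of solutions
$$W_N=\{(F,F',y):(F,y)\in X_N,\ (F',y)\in X_N\},$$
with the projection $P_N:W_N\to X_N$ given by $(F,F',y)\mapsto(F,y)$. The fibre of $P_N$ over $(F,y)$ is $\pi_N^{-1}(y)$.

Choose $v\in S_n$ and, for each $s$, one of the formulas $c_s$ from Lemma 3. Use disjoint sets of variables for different $s$. These choices define morphisms
$$\psi_N:G_N\times T_N\to W_N,\qquad(g,t)\mapsto\big(gB_N,\ gvB_N,\ (g\cdot c_s(t))_s\big).$$
By the Bruhat decomposition, every pair of complete flags has the form $(gB,gvB)$. So the images of these finitely many maps $\psi_1$ cover $W_1$.

For at least one choice, $P_1\psi_1$ is dominant and $\dim\operatorname{im}\psi_1\ge\dim X+f_1$. Otherwise a general fibre of $P_1$ would be covered by finitely many sets that are empty or have dimension less than $f_1$.

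Fix such a choice, and regard $\psi_N$ as a map into the smooth variety $\mathcal F_N^2\times M_{nN}^r$. At a general point $\zeta\in G\times T_1$ we have
$$\operatorname{rank}d\psi_1\ge\dim X+f_1,\qquad\operatorname{rank}d(P_1\psi_1)=\dim X.$$

At the point $\zeta\otimes1_N$ we have
$$d\psi_N=d\psi_1\otimes\mathrm{id}_{M_N}. \tag{4}$$
Indeed, $\psi_N$ is built from sums, products and inverses in the same way for every $N$. Apply the rules $d(ab)=da\,b+a\,db$ and $d(a^{-1})=-a^{-1}da\,a^{-1}$. Every undifferentiated factor has scalar $N\times N$ blocks, and these commute with $M_N$. Finally, the tangent space of $\mathcal F_N$ at $(g\otimes1_N)B_N$ is $(M_n/g\mathfrak b)\otimes M_N$. This proves (4).

By (4), both ranks are multiplied by $N^2$. Hence the irreducible variety $\overline{\operatorname{im}\psi_N}\subseteq W_N$ has dimension at least $N^2(\dim X+f_1)$. It dominates $X_N$, since $X_N$ is irreducible of dimension $N^2\dim X$. A general fibre of $P_N$ therefore has dimension at least $N^2f_1$. ∎

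*Proof of Theorem B.* The first assertion follows from Theorem 4 and Lemma 1(a). For the second, inflation multiplies lengths by $N^2$, so we may assume $\ell(u)+\ell(v)=\ell(w)$. In the subring $H^*(\mathcal F_N)$, the Schubert class dual to $\sigma_{w\otimes1_N}$ is $\sigma_{w_0w\otimes1_N}$. Apply the first assertion to $u,v,w_0w$. ∎

Theorem 4 lets us choose the left and right parameters independently.

**Corollary 5.** *For all parameters $x,x'$ of any sizes $d,e$,*
$$\dim\ker\Phi_{x,x'}\ge de\,\delta.$$

*Proof.* It suffices to treat general $(x,x')$. Form the parameter $x\oplus x'$ of size $d+e$. Then
$$\Phi_{x\oplus x',\,x\oplus x'}=\Phi_{x,x}\oplus\Phi_{x,x'}\oplus\Phi_{x',x}\oplus\Phi_{x',x'}.$$
With $x_0$ as above, the four nullities at $(x_0\otimes1_d,x_0\otimes1_e)$ are $d^2\delta$, $de\delta$, $de\delta$ and $e^2\delta$. For general $(x,x')$ they are at most these numbers. Their sum is at least $\delta_{d+e}=(d+e)^2\delta$, so all four bounds are equalities. ∎

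## 4. A min–max formula

We use the shrunk-subspace description of noncommutative rank, due to Fortin and Reutenauer [FR]. See [IQS] for the formulation with matrix substitutions.

> Let $\mathcal M\subseteq\operatorname{Hom}(E,E')$ be a linear space of maps between finite-dimensional complex vector spaces. For a subspace $S\subseteq E$, let $\mathcal MS$ be the span of all its images. Then
> $$\max_{S}\,(\dim S-\dim\mathcal MS)=\min_{e\ge1}\ \min_{T\in\mathcal M\otimes M_e}\frac{\dim\ker T}{e}. \tag{5}$$

The rectangular case follows from the square case by padding with zeros.

For a chain $L$, put $\mathfrak n_L=\{Y\in\mathfrak n:Ye_j\in L_j\text{ for all }j\}$. These are exactly the subspaces of $\mathfrak n$ stable under right multiplication by $\mathfrak b$. Indeed, the $E_{jj}$ split such a subspace into columns, and the $E_{jk}$ with $j<k$ make the column spaces nested.

For a parameter $x$ of size $1$, define
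$$R_s(L)=\begin{cases}\{Y\in R_s:b_sY\in\mathfrak n_L\}&\text{(Schubert)},\\ \{Y\in R_s:A_sY\in\mathfrak n_L,\ YH_s\subseteq\mathfrak n_L\}&\text{(Hessenberg)}.\end{cases}$$
The *excess* of $L$ is
$$\varepsilon(x,L)=\sum_s\dim R_s(L)-\sum_j\dim L_j.$$

**Theorem 6.** *For every $x$ of size $1$ we have $\max_L\varepsilon(x,L)\ge\delta$. Equality holds for general $x$.*

*Proof.* The map $\Phi_{x,x}$ sends $\bigoplus_sR_s(L)$ into $\mathfrak n_L$. So $\varepsilon(x,L)\le\dim\ker\Phi_{x,x}$, and the right side is $\delta$ for general $x$.

Now fix any $x$. Let $\mathcal M$ be the linear space of maps $\bigoplus_sR_s\to\mathfrak n$ of the form
$$(Y_s)\longmapsto\sum_{s\text{ Schubert}}b_sY_sc_s+\sum_{s\text{ Hessenberg}}(A_sY_sc_s-Y_sA'_s),$$
with $c_s\in\mathfrak b$ and $A'_s\in H_s$. Elements of $\mathcal M\otimes M_e$ are given by the same expression, with $Y_s\in R_s\otimes M_{1\times e}$, $c_s\in\mathfrak b\otimes M_e$ and $A'_s\in H_s\otimes M_e$.

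For a general element, all $c_s$ are invertible. Substituting $Y_sc_s^{-1}$ for $Y_s$ in the Hessenberg terms then turns it into a map $\Phi_{x,x'}$ with $x'$ of size $e$. By Corollary 5, every element of $\mathcal M\otimes M_e$ therefore has nullity at least $e\delta$.

By (5), some subspace $S$ satisfies $\dim S-\dim\mathcal MS\ge\delta$. The space $\mathcal MS$ is stable under right multiplication by $\mathfrak b$, so it equals $\mathfrak n_L$ for a chain $L$. Taking one $c_s$ or $A'_s$ nonzero at a time shows that $S\subseteq\bigoplus_sR_s(L)$. Thus $\varepsilon(x,L)\ge\delta$. ∎

*Proof of Theorem C.* For the Schubert condition of $u_s$, the space $R_s$ consists of the matrices whose $j$th column lies in $U_j(u_s)$ for every $j$. Hence $\dim R_s(L)=\sum_j\dim(L_j\cap b_sU_j(u_s))$. Apply Theorem 6 and Lemma 1(a). ∎

## 5. The algorithm

We use the following theorem of Arvind, Chatterjee and Mukhopadhyay.

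> Given square rational matrices $T_0,T_1,\dots,T_a,T'_1,\dots,T'_b$ of the same size, one can decide in deterministic polynomial time whether there are $d,e\ge1$ and matrices $P_i\in M_d$, $Q_j\in M_e$ such that
> $$T_0\otimes1_d\otimes1_e+\sum_iT_i\otimes P_i\otimes1_e+\sum_jT'_j\otimes1_d\otimes Q_j \tag{6}$$
> is invertible.

This is the case $k=2$ of [ACM, Theorem 1]. It is stated there in terms of rank over the skew field of [KVV]. The equivalence with invertibility of an evaluation (6) is recalled in [ACM, §1.1].

*Proof of Theorem D.* By Lemma 1, it suffices to decide whether $\delta=0$. Let $m=\sum_s\dim R_s$. If $m>D$, then $\delta>0$ by Lemma 2. Assume $m\le D$.

Introduce two groups of variables.

- The *left* variables are the free entries of matrices $b_s\in\mathfrak b$ (for Schubert $s$) and $A_s\in H_s$ (for Hessenberg $s$).
- The *right* variables are the free entries of matrices $c_s\in\mathfrak b$ (for Schubert $s$) and $A'_s\in H_s$ (for Hessenberg $s$).

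Take unknowns $Y_s\in R_s$ for all $s$, and $Z_s\in\mathfrak n$ for Schubert $s$. Consider the linear map that sends them to the following elements of $\mathfrak n$:
$$Z_s-b_sY_s\quad(s\text{ Schubert}),\qquad\sum_{s\text{ Schubert}}Z_sc_s+\sum_{s\text{ Hessenberg}}(A_sY_s-Y_sA'_s). \tag{7}$$
Its matrix is affine-linear in the variables, with coefficients $0,\pm1$. It has at most $(r+1)D$ rows, and $D-m$ more rows than columns. Append $D-m$ columns of new left variables to obtain a square matrix $T$.

We claim that $\delta=0$ if and only if $T$ has an invertible evaluation of the form (6).

Suppose $\delta=0$. Choose $x$ of size $1$ with $\Phi_{x,x}$ injective, and set $c_s=b_s^{-1}$ and $A'_s=A_s$. Then (7) is injective, and the extra columns can be chosen to make $T$ invertible.

Conversely, suppose some evaluation is invertible. Identify $\mathbb C^d\otimes\mathbb C^e$ with $M_{d\times e}$, so that left variables act by left multiplication and right variables, after transposition, by right multiplication. After a small perturbation, all $b_s$ and $c_s$ are invertible. The evaluated map (7) is injective. Eliminating the $Z_s$ shows that $\Phi_{x,x'}$ is injective, where $b'_s=c_s^{-1}$. Corollary 5 gives $\delta=0$.

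This proves the claim, and the quoted algorithm decides it. Finally, $c_{u,v}^w\ne0$ if and only if $\ell(u)+\ell(v)=\ell(w)$ and $\sigma_u\sigma_v\sigma_{w_0w}\ne0$. ∎

## 6. Proof of Theorem A

Take the two Hessenberg conditions $h(j)=\min(j+p,n)$ and $h'(j)=\min(j+q,n)$. Their spaces $R$ have dimensions $\binom{n-p}2$ and $\binom{n-q}2$. So (1) is necessary, by Lemmas 1(b) and 2.

Assume (1). By taking adjoints we may suppose $p\le q$. If $p=0$, then $q=n-1$ and the claim is Schur's theorem. So let $p\ge1$.

By Theorem 6, it suffices to find one pair $(A,C)\in H\times H'$ for which no chain has positive excess. For the first condition, the first $p$ columns of $Y\in R$ vanish, and column $j+p$ lies in $F_{j-1}$. The requirement $YH\subseteq\mathfrak n_L$ says that this column lies in $L_j$. The second condition is similar. Hence
$$\varepsilon(L)=\sum_{j=1}^{n-p}\dim(L_j\cap A^{-1}L_{j+p})+\sum_{j=1}^{n-q}\dim(L_j\cap C^{-1}L_{j+q})-\sum_{j=1}^n\dim L_j,$$
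where $A^{-1}$ and $C^{-1}$ denote preimages.

We will choose injections
$$\alpha:[n-1-p]\to[n-1],\qquad\beta:[n-1-q]\to[n-1]$$
with $\alpha(i)\le i+p$ and $\beta(i)\le i+q$. We then set $Ae_i=e_{\alpha(i)}$ and $Ce_i=e_{\beta(i)}$, with the remaining columns zero.

### Step 1. Coordinate chains suffice

Write $P_S$ for orthogonal projection onto $S$. Given a chain $L$, put $\omega_j(i)=\|P_{L_j}e_i\|^2$. These numbers lie in $[0,1]$, are nondecreasing in $j$, and vanish for $i\ge j$. Also $\sum_i\omega_j(i)=\dim L_j$.

Let $S=L_j\cap A^{-1}L_{j+p}$ with $j\le n-p$. The map $A$ is an isometry on $F_{n-1-p}$, which contains $S$. So for $i\le n-1-p$,
$$\|P_Se_i\|^2=\|P_{AS}e_{\alpha(i)}\|^2\le\min\big(\omega_j(i),\ \omega_{j+p}(\alpha(i))\big).$$
Summing over $i$ bounds $\dim S$. The same argument applies to $C$.

For $0<\theta<1$, the spaces $L_j^\theta=\langle e_i:\omega_j(i)>\theta\rangle$ form a chain. The bounds above give $\varepsilon(L)\le\int_0^1\varepsilon(L^\theta)\,d\theta$. So it suffices to treat chains of coordinate subspaces.

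### Step 2. A numerical inequality

A coordinate chain is determined by the integers $y(i)=\#\{j:e_i\in L_j\}$, which are subject only to $0\le y(i)\le n-i$. Put $y(i)=0$ for $i>n$, and write $t_+=\max(t,0)$. The excess equals
$$\sum_{i<n-p}\min\big((y(i)-p)_+,\,y(\alpha(i))\big)+\sum_{i<n-q}\min\big((y(i)-q)_+,\,y(\beta(i))\big)-\sum_iy(i).$$

Suppose $y(\alpha(i))<y(i)-p$. We may increase $y(\alpha(i))$ by one, because $y(i)-p\le n-\alpha(i)$. This raises one of the minima by one and lowers none, so the excess does not decrease. The same holds for $\beta$. We may therefore assume
$$y(\alpha(i))\ge y(i)-p,\qquad y(\beta(i))\ge y(i)-q \tag{8}$$
on the respective domains. The excess is then $-\sum_i\varphi(y(i))$, where
$$\varphi(t)=t-(t-p)_+-(t-q)_+=\min(t,p)-(t-q)_+.$$

We must choose $\alpha$ and $\beta$ so that (8) implies $\sum_i\varphi(y(i))\ge0$. Since $\varphi\ge0$ on $[0,p+q]$, any choice works if $n\le p+q+1$. From now on let $n>p+q+1$.

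### Step 3. The choice of $\alpha$

Take $\alpha(i)=i+p$. Then $y(i+p)\ge y(i)-p$ for all $i\ge1$. For $t\ge0$ define
$$f(t)=\sum_{k\ge0}\varphi\big((t-kp)_+\big)=\min(t,q)-\sum_{k\ge1}(t-q-kp)_+.$$
The function $f$ is concave, is nonincreasing on $[q,\infty)$, and satisfies $f(0)=0$ and $f\le q$.

We claim that, for $1\le i\le n$,
$$\sum_{k\ge0}\varphi(y(i+kp))\ge\min\big(y(i),\,f(n-i)\big). \tag{9}$$
Put $y_k=y(i+kp)$ and $\bar y=\max_ky_k$. Observe that
$$\varphi(t)=\operatorname{length}\big((t-p,t]\cap(0,q]\big)-(t-p-q)_+.$$
The intervals $(y_k-p,y_k]$ cover $(0,\bar y]$, because $y_{k+1}\ge y_k-p$ and $y_k$ is eventually zero. If $\bar y\le q$, the sum in (9) is therefore at least $\bar y\ge y(i)$. If $\bar y>q$, it is at least $q-\sum_k(y_k-p-q)_+$. This is at least $f(n-i)$, since $y_k\le(n-i-kp)_+$. This proves (9).

For $a\in[p]$ put
$$f_a=f(n-a),\qquad m_a=n-a-q,\qquad z_a=(y(a)-q)_+.$$
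Then $0\le z_a\le m_a$. Hypothesis (1) says exactly that
$$\sum_{a=1}^pf_a=\sum_{t=1}^{n-1}\varphi(t)=\binom n2-\binom{n-p}2-\binom{n-q}2\ge0. \tag{10}$$
In particular some $f_a$ is nonnegative. By concavity, $f\ge0$ on $[0,n-p]$.

Let $\Sigma_a=\sum_{k\ge0}\varphi(y(a+kp))$. Apply (9) with $i=a+p$, and use $f(n-a-p)\ge0$. This gives
$$\begin{aligned}\Sigma_a&\ge\min(y(a),p)-z_a+\min\big((y(a)-p)_+,\,f(n-a-p)\big)\\&=\min\big(y(a),\,p+f(n-a-p)\big)-z_a.\end{aligned}$$
Since $f_a=\varphi(n-a)+f(n-a-p)=p-m_a+f(n-a-p)$, we obtain
$$\Sigma_a\ge\min\big(y(a),\,m_a+f_a\big)-z_a. \tag{11}$$

### Step 4. The choice of $\beta$

Some $\Sigma_a$ may be negative. We choose $\beta$ so that the other residue classes compensate for them.

Let $\bar f$ be the mean of the $f_a$, which is nonnegative by (10), and put $g_a=\bar f-f_a$. The $g_a$ sum to zero, and
$$\max g-\min g\le f(n-1-p)-f(n-1)=-\varphi(n-1)=n-1-p-q.$$
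The right side is less than every $m_a$.

Order $[p]$ as $a_1,\dots,a_p$ so that all partial sums of the $g_{a_k}$ lie in $[\min g,\max g]$. To do so, append a negative term when the current sum is positive, and a nonnegative term otherwise. Put
$$\tau_k=g_{a_1}+\dots+g_{a_k}-\min g.$$
Since $\tau_0=\tau_p$, we may read $k$ modulo $p$. We have
$$0\le\tau_k\le m_{a_k},\qquad\tau_{k-1}\le\tau_k+f_{a_k}\le\tau_k+q. \tag{12}$$

Define $\beta(a_k)=a_{k+1}$, and $\beta(i)=i$ for $p<i\le n-1-q$. This is an injection, and $\beta(i)\le i+q$ because $p\le q$. It does not depend on $y$.

Let $y$ satisfy (8), and put $\gamma_k=\min(z_{a_k},\tau_k)$. Fix $k$ and write $a=a_k$. Then
$$\begin{aligned}\Sigma_a+\gamma_k&\ge\min\big(y(a),\,m_a+f_a\big)-(z_a-\tau_k)_+\\&\ge\min\big(y(a),\ q+\tau_k,\ f_a+\tau_k\big)\\&\ge\min(z_{a_{k-1}},\tau_{k-1})=\gamma_{k-1}.\end{aligned}$$
The first line is (11). The second uses
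$$y(a)-(z_a-\tau_k)_+=\min(y(a),q+\tau_k)\qquad\text{and}\qquad(z_a-\tau_k)_+\le m_a-\tau_k.$$
The third uses (12), together with $y(a_k)\ge z_{a_{k-1}}$ from (8).

Summing over $k$ modulo $p$ gives $\sum_i\varphi(y(i))=\sum_a\Sigma_a\ge0$. So no chain has positive excess. Theorem 6 gives $\delta=0$, and Lemma 1(b) completes the proof. ∎

## References

- [ACM] V. Arvind, A. Chatterjee, P. Mukhopadhyay, *Trading determinism for noncommutativity in Edmonds' problem*, FOCS 2024; arXiv:2404.07986.
- [AD1] J. An, D. Ž. Đoković, *Universal subspaces for compact Lie groups*, J. Reine Angew. Math. 647 (2010).
- [AD2] J. An, D. Ž. Đoković, *Zero patterns and unitary similarity*, J. Algebra 324 (2010).
- [Be] P. Belkale, *Geometric proofs of Horn and saturation conjectures*, J. Algebraic Geom. 15 (2006).
- [BK] P. Belkale, S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).
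- [CB] W. Crawley-Boevey, *On homomorphisms from a fixed representation to a general representation of a quiver*, Trans. Amer. Math. Soc. 348 (1996).
- [Cu] C. W. Curtis, *A further refinement of the Bruhat decomposition*, Proc. Amer. Math. Soc. 102 (1988).
- [De] V. Deodhar, *On some geometric aspects of Bruhat orderings I*, Invent. Math. 79 (1985).
- [DM] J. De Loera, T. McAllister, *On the computation of Clebsch–Gordan coefficients and the dilation effect*, Experiment. Math. 15 (2006).
- [FR] M. Fortin, C. Reutenauer, *Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank*, Sém. Lothar. Combin. 52 (2004).
- [FW] C. K. Fong, P. Y. Wu, *Band-diagonal operators*, Linear Algebra Appl. 248 (1996).
- [IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017).
- [Kle] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).
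- [Kly] A. Klyachko, *Stable bundles, representation theory and Hermitian operators*, Selecta Math. 4 (1998).
- [KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).
- [KVV] I. Klep, V. Vinnikov, J. Volčič, *Multipartite rational functions*, Doc. Math. 25 (2020).
- [Lo] W. E. Longstaff, *On tridiagonalization of matrices*, Linear Algebra Appl. 109 (1988).
- [MNS] K. Mulmuley, H. Narayanan, M. Sohoni, *Geometric complexity theory III*, J. Algebraic Combin. 36 (2012).
- [Pa] V. Pati, *Unitary tridiagonalisation in $M(4,\mathbb C)$*, Proc. Indian Acad. Sci. Math. Sci. 111 (2001).
- [PR1] I. Pak, C. Robichaux, *Vanishing of Schubert coefficients in probabilistic polynomial time*, arXiv:2509.16467.
- [PR2] I. Pak, C. Robichaux, *Saturation property fails for Schubert coefficients*, arXiv:2601.04182.
- [PS] I. Pak, Z. Slonim, *Stretched Schubert coefficients are eventually quasi-polynomial*, arXiv:2604.27107.
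- [Pu] K. Purbhoo, *Vanishing and nonvanishing criteria in Schubert calculus*, Int. Math. Res. Not. (2006).
- [Sc] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).
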